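\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,width=15.2cm,top=3.5cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\FS}{\omega_{\rm FS}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Wc}{\mathscr{W}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\title{\bf Extremality of activity currents and equidistribution of special hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
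\maketitle

\begin{abstract}
Consider an algebraic family of rational maps with an active marked point, over a base of dimension at least $2$. We prove that the activity current is extremal if and only if the marked family does not come from a curve. If it does not, and the maps are not all polynomials, then every sequence of distinct irreducible hypersurfaces on which the marked point is preperiodic equidistributes towards the activity current.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} bifurcation currents, equidistribution, extremal currents, special subvarieties.

\medskip
\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32U40, 37F46, 37F80, 37P45.

\section{Introduction}

Let $X\subset\P^{N_0}$ be a connected projective manifold of dimension $m\ge2$, with its Fubini--Study form $\omega$, and let $\Lambda\subset X$ be a dense Zariski open set. Let $(f_\lambda)_{\lambda\in\Lambda}$ be an algebraic family of rational maps of degree $d\ge 2$, and let $a:\Lambda\to\P^1$ be a morphism, called the marked point. Put $a_n(\lambda):=f_\lambda^n(a(\lambda))$. The \emph{activity current}
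$$T:=\lim_{n\to\infty}d^{-n}a_n^*\FS$$
is a closed positive $(1,1)$-current on $\Lambda$ with continuous potentials \cite{DeM,DF}. Its support is the set where the sequence $(a_n)$ is not normal. We always assume that $T\ne0$.

Call an irreducible algebraic hypersurface of $\Lambda$ \emph{special} if $a_i=a_j$ on it for some $i\ne j$. For a marked critical point, Dujardin--Favre \cite{DF} proved that the divisors $\{a_i=a_j\}$, suitably normalized, converge to $T$. These divisors are usually reducible, and their theorem leaves open how the individual components are distributed. We answer this question for non-polynomial families. We also decide, for all families, whether $T$ can be decomposed. Two definitions are needed.

We say that $(f,a)$ is \emph{fibered} if the image of the moduli map
$$\Lambda\to({\rm Rat}_d\times\P^1)/{\rm PGL}_2,\qquad \lambda\mapsto[f_\lambda,a(\lambda)],$$
has dimension at most $1$. We say that $f$ is \emph{polynomial} if every $f_\lambda$ has an exceptional point, that is, a point with finite backward orbit. If $f$ is not polynomial, the parameters with this property form a proper algebraic subset of $\Lambda$. We write $\|S\|:=\int_\Lambda S\wedge\omega^{m-1}$ for the mass of a positive $(1,1)$-current and $\deg H:=\|[H]\|$. The mass of $T$ is finite, and we extend $T$ by zero to $X$. Here are our results.

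\begin{theorem}\label{thm:extremal}
The current $T$ is extremal among closed positive $(1,1)$-currents on $\Lambda$ if and only if $(f,a)$ is not fibered.
\end{theorem}

\begin{theorem}\label{thm:equi}
Assume that $(f,a)$ is not fibered and that $f$ is not polynomial.
\begin{enumerate}
\item[(1)] Let $(H_j)$ be a sequence of pairwise distinct irreducible algebraic hypersurfaces of $\Lambda$ such that $\int_{H_j}T\wedge\omega^{m-2}=o(\deg H_j)$. This holds, for instance, if all $H_j$ are special. Then
$$\frac{[H_j]}{\deg H_j}\to\frac{T}{\|T\|}$$
in the sense of currents on $X$.
\item[(2)] Let $S$ be a closed positive $(1,1)$-current of finite mass on $\Lambda$ which has no mass on hypersurfaces. If $S\wedge T=0$, then $S$ is a multiple of $T$.
\end{enumerate}
\end{theorem}

Both theorems apply to each marked critical point on the space of rational maps of degree $d$. More generally, they apply to any active marked point in a non-polynomial family whose image in moduli space has dimension at least $2$. The integral in (1) is the geometric canonical height of $a$ along $H_j$; see Gauthier--Vigny \cite{GV}. Theorem \ref{thm:extremal} implies that the activity locus of a non-fibered pair is connected. Under the assumptions of Theorem \ref{thm:equi}, an open set which meets the activity locus meets all but finitely many special hypersurfaces.

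Some assumptions are needed. For a fibered pair, the special hypersurfaces have bounded degree, so they cannot equidistribute. For a family of polynomials, one has $T=\ddc G$ with $G=\lim d^{-n}\log^+|a_n|$, and $S=\ddc\max(G,1)$ violates (2).

Let us compare with earlier work. The theorem of \cite{DF} and its refinement by Okuyama \cite{Oku} concern whole divisors. DeMarco--Mavraki--Ye \cite{DMY} showed that moduli space contains only finitely many positive-dimensional subvarieties of bounded degree in which postcritically finite maps are Zariski dense. Part (1) describes the limit of single components, and is a dynamical counterpart of the theorem of Clozel--Ullmo \cite{CU} for Shimura varieties. Extremality and uniqueness are classical for Green currents of H\'enon maps \cite{FS} and of K3 automorphisms \cite{Can}. Those proofs iterate the map, and no such map acts on parameter space. Koike \cite{Koi} showed that two distinct smooth semipositive forms in a class of numerical dimension one give rise to Levi-flat hypersurfaces. We use the Hodge index theorem in a related way, for currents that are neither smooth nor controlled at infinity. We then pass to the dynamical plane by the similarity method of Tan Lei \cite{Tan} and Buff--Epstein \cite{BE}, and conclude with a local variant of the converse of Brolin's theorem \cite{Lop,OS}.

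\section{Activity currents}\label{sec:activity}

This section collects the facts about activity currents that we need. We refer to \cite{DF} for their construction and to \cite{Dem,GZ} for pluripotential theory. We put $\ddc=\frac i\pi\partial\dbar$. \emph{Until the end of Section \ref{sec:equi}, where the general case is deduced by slicing, we assume that $m=2$.}

The current $T$ has no mass on curves, so we may remove a curve from $\Lambda$. We can therefore assume that $X\setminus\Lambda$ is the zero set of a section $\sigma$ of an ample line bundle, and that $f_\lambda$ has a homogeneous lift $F_\lambda$ whose coefficients are regular on $\Lambda$. If $f$ is polynomial and $(f,a)$ is not fibered, then a general $f_\lambda$ has exactly one exceptional point. In this case we shrink $\Lambda$ and conjugate so that this point is $\infty$.

Fix $\psi:=\epsilon\log\|\sigma\|-C$, with constants chosen so that $\psi\le-1$ and $\ddc\psi\ge-\omega$. The resultant of $F_\lambda$ is invertible on $\Lambda$. Hence the continuous function
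$$g(\lambda,[Z]):=\lim_{n\to\infty} d^{-n}\log\|F_\lambda^n(Z)\|-\log\|Z\|$$
satisfies $|g|\le C|\psi|$. Put $\hat f(\lambda,z):=(\lambda,f_\lambda(z))$ and $\hat T:=\FS+\ddc g$. The current $\hat T$ is positive and $\hat f^*\hat T=d\cdot\hat T$. Its slice over $\lambda$ is the equilibrium measure of $f_\lambda$. We have $({\rm id},a_n)^*\hat T=d^nT$, so
\begin{equation}\label{eq:approx}
T=\theta_n+\ddc g_n,\qquad\theta_n:=d^{-n}a_n^*\FS,\qquad|g_n|\le Cd^{-n}|\psi|.
\end{equation}
Since $\theta_n\wedge\theta_n=0$, we get $T\wedge T=0$. If $a_i=a_j$ on a curve $H$, then $d^iT|_H=d^jT|_H$. Thus $T$ vanishes on special curves.

Cut-off functions of the following kind are also used in \cite{GV}.

\begin{lemma}\label{lem:cutoff}
There are smooth functions $\chi_k\ge 0$, supported in $\{|\psi|\le2k\}$ and increasing to $1$, with the following property. For every closed positive $(1,1)$-current $R$ on $\Lambda$, the measure $\ddc\chi_k\wedge R$ has total variation at most $C\|R\|/k$.
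\end{lemma}

\begin{proof}
Take $\chi_k=\chi(\psi/k)$, where $\chi$ is smooth and non-decreasing, $\chi=0$ on $(-\infty,-3/2]$ and $\chi=1$ on $[-1,0]$. Write $\chi=\chi^+-\chi^-$ with $\chi^\pm$ smooth, convex and zero on $(-\infty,-2]$. The functions $k\chi^\pm(\psi/k)$ are $C\omega$-psh and have compact support. By Stokes' theorem, the positive measures $\big(C\omega+k\,\ddc\chi^\pm(\psi/k)\big)\wedge R$ have mass $C\|R\|$.
\end{proof}

Integrating \eqref{eq:approx} against $\chi_kR$ and letting $k\to\infty$ gives
\begin{equation}\label{eq:mass}
\int_\Lambda\theta_n\wedge R\le\int_\Lambda T\wedge R+Cd^{-n}\|R\|,
\end{equation}
and the same inequality with $T$ and $\theta_n$ exchanged. In particular, $\|T\|=\lim\|\theta_n\|$ is finite.

We use McMullen's rigidity theorem in the following form.

\begin{theorem}[\cite{McM87,McM94}]\label{thm:mcmullen}
Let $(f_t)$ be an algebraic family over an irreducible curve $H$. Assume that the multiplier is constant along all but finitely many irreducible curves of periodic points in $H\times\P^1$. Then the family is isotrivial or consists of flexible Latt\`es maps.
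\end{theorem}

Indeed, the periods of attracting cycles are then bounded. So the family is stable by \cite[Theorem 4.2]{McM94}, and stable algebraic families are classified in \cite{McM87}.

We now set up the similarity between parameter space and the dynamical plane.

\begin{lemma}\label{lem:chart}
Assume that $(f,a)$ is not fibered, and let $O$ be an open set meeting $\supp T$. There are a special curve $H$, a point $\lambda_0\in H\cap O$ and coordinates $(t,z)$ centered at $\lambda_0$ with $H=\{z=0\}$, such that:
\begin{enumerate}
\item[(i)] $f$ is not isotrivial along $H$, and $f|_H$ is not polynomial unless $f$ is;
\item[(ii)] $a_k(\lambda)=\varphi_\lambda(z^e)$ near $\lambda_0$, for some integers $k\ge0$ and $e\ge1$.
\end{enumerate}
Here $\varphi_\lambda$ is the linearizing map of a repelling periodic point of period $N$ and multiplier $\rho(\lambda)$, so that $f_\lambda^N(\varphi_\lambda(\zeta))=\varphi_\lambda(\rho(\lambda)\zeta)$.
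\end{lemma}

\begin{proof}
By Montel's theorem, every point of $\supp T$ is a limit of parameters at which some $a_k$ lands on a repelling cycle. Near such a parameter, the zero set of $\varphi_\lambda^{-1}(a_k(\lambda))$ consists of pieces of special curves. Infinitely many special curves arise in this way in $O$, because $T$ has no mass on curves.

If $f$ is isotrivial along a special curve, then the moduli map contracts this curve, since a rational map has finitely many points of given preperiod and period. The moduli map is generically finite, so it contracts finitely many curves. Hence we can choose $H$ satisfying (i). For $\lambda_0$ we take a general point of the corresponding piece of $H$.
\end{proof}

In these coordinates, choose $r(t)$ with $r(t)^e=\rho(t,0)$. On a small bidisc $\Delta\times D$, put
$$L_n(t,z):=(t,r(t)^{-n}z),\qquad\Psi_n:=(L_n,a_{k+nN}\circ L_n),\qquad\Psi(t,z):=\big((t,0),\varphi_{(t,0)}(z^e)\big).$$
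We have $a_{k+nN}(\lambda)=\varphi_\lambda(\rho(\lambda)^nz^e)$, and $\rho(L_n(t,z))^n/\rho(t,0)^n\to1$ since $n|r(t)|^{-n}\to0$. Therefore
\begin{equation}\label{eq:similar}
\Psi_n\to\Psi\ \text{ uniformly},\qquad d^{k+nN}L_n^*T=\Psi_n^*\hat T .
\end{equation}
The map $\Psi$ takes values in $H\times\P^1$ and is locally biholomorphic where $z\ne0$. It follows from \eqref{eq:similar} that $(t_0,0)$ lies in the support of the slice of $T$ on $\{t=t_0\}$, for every $t_0\in\Delta$.

\section{Functions of small growth}

In this section we describe the currents whose intersection with $T$ vanishes in terms of their potentials.

\begin{definition}
A function $u$ on $\Lambda$ has \emph{small growth} if $u-\delta|\psi|$ is bounded above for every $\delta>0$. We denote by $\Pc$ the set of $T$-psh functions of small growth. Here $u$ is called $T$-psh if its sum with any local potential of $T$ is psh.
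\end{definition}

A subharmonic function of small growth on an algebraic curve extends across the punctures, and so it is constant. Hence \emph{a psh function of small growth on $\Lambda$ is constant}. For the same reason, \emph{every $u\in\Pc$ is constant on each special curve}.

\begin{lemma}\label{lem:energy}
Let $u\in\Pc$ and $S:=T+\ddc u$.
\begin{enumerate}
\item[(i)] Assume that $u$ is bounded below. Then $\|S\|=\|T\|$. Moreover, let $R$ be a closed positive $(1,1)$-current of finite mass with $T\wedge R=0$. Then $S\wedge R=0$, and $\phi(u)R$ is closed for every bounded Borel function $\phi$.
\item[(ii)] If $u=0$ almost everywhere for $T\wedge\omega$, then $u\le0$ on $\Lambda$ and $u=0$ on $\supp T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For any closed positive $R$ of finite mass, Lemma \ref{lem:cutoff} gives
$$\Big|\int\chi_k(S-T)\wedge R\Big|=\Big|\int u\,\ddc\chi_k\wedge R\Big|\le(2k\delta+C_\delta)\frac{C\|R\|}{k}.$$
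Thus $\int S\wedge R=\int T\wedge R$. This gives $\|S\|=\|T\|$, and $S\wedge R=0$ when $T\wedge R=0$.

Assume that $T\wedge R=0$. If $\phi$ is convex with $0\le\phi'\le1$, then $\phi(u)$ belongs to $\Pc$ and is bounded below. Therefore $\ddc(\phi(u)R)=0$. By linearity, this holds for every smooth $\phi$ whose derivative has compact support. This class of functions is stable under squaring. So $v:=\phi(u)$ satisfies
$$2\,dv\wedge d^cv\wedge R=\ddc(v^2R)-2v\,\ddc(vR)=0 .$$
By the Cauchy--Schwarz inequality, $vR$ is closed. Bounded Borel functions are reached by dominated convergence.

(ii) Put $v:=\max(u,0)$ and $S':=T+\ddc v$. As $e^{-v}$ is bounded, $\int\chi_k\,\ddc e^{-v}\wedge\omega$ tends to $0$. Expanding $\ddc e^{-v}$, we obtain
$$\int e^{-v}dv\wedge d^cv\wedge\omega=\int e^{-v}(S'-T)\wedge\omega\le\|S'\|-\|T\|=0 .$$
So $v=0$. Finally, $u\ge0$ on $\supp T$ by upper semicontinuity.
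\end{proof}

Choose birational morphisms of smooth projective surfaces $\cdots\to X_{n+1}\to X_n\to\cdots\to X$ which are isomorphisms over $\Lambda$ and such that $a_n$ extends to $X_n$. Then $\theta_n$ is a smooth form on $X_n$ and $\{\theta_n\}^2=0$. We still write $\omega$ for the pull-back of $\omega$. As in \cite{BFJ}, we apply the Hodge index theorem on all these surfaces at once.

\begin{proposition}\label{prop:hodge}
Let $S_n$ be closed positive $(1,1)$-currents on $X_n$, compatible under push-forward, and let $S$ be their common restriction to $\Lambda$. Assume that
$$\{S_n\}^2\ge0\quad\text{and}\quad\{S_n\}\cdot\{\theta_n\}\to0 .$$
Then $S=cT+\ddc u$, where $c=\{S_n\}\cdot\{\omega\}/\|T\|$ and $u$ is a $cT$-psh function of small growth.

The assumptions hold for the trivial extensions of any closed positive current $S$ of finite mass on $\Lambda$ which has no mass on curves and satisfies $S\wedge T=0$.
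\end{proposition}

\begin{proof}
On a projective surface, a closed positive current with no mass on curves has a nef class \cite{Dem92}. Together with \eqref{eq:mass}, this proves the last assertion. In particular, the assumptions hold for the trivial extensions $T_n$ of $T$.

For $n$ large, put $c_n:=\{S_n\}\cdot\{\omega\}/\|\theta_n\|$ and $\beta_n:=\{S_n\}-c_n\{\theta_n\}$. Then $c_n\to c$, $\beta_n\cdot\{\omega\}=0$ and
$$-\beta_n^2\le2c_n\{S_n\}\cdot\{\theta_n\}\to0 .$$
Fix $l$ and let $\beta_{n,l}$ be the push-forward of $\beta_n$ to $X_l$. It is orthogonal to $\{\omega\}$, and $-\beta_{n,l}^2\le-\beta_n^2$. The intersection form is negative definite on $\{\omega\}^\perp\subset H^{1,1}(X_l,\R)$. Hence $\beta_{n,l}\to0$. Applying this to both $(T_n)$ and $(S_n)$, we get $\{S_l\}=c\{T_l\}$. So $S_l-cT_l=\ddc u$ on $X_l$. Pushing forward to $X$ shows that $u$ can be taken independent of $l$.

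It remains to bound $u$. By \eqref{eq:approx}, the function $v:=g_l+Cd^{-l}\psi$ is non-positive and satisfies $\theta_l+Cd^{-l}\omega+\ddc v\ge T$ on $\Lambda$. So it extends to a quasi-psh function on $X_l$, and $\theta_l+Cd^{-l}\omega+\ddc v\ge T_l$ there. Consequently $u+cv$ is quasi-psh on $X_l$, hence bounded above. This gives $u\le C_l+2cCd^{-l}|\psi|$ for every $l$.
\end{proof}

\section{Invariant potentials on Julia sets}

We show here that only polynomials admit a canonical choice of local potentials for the equilibrium measure. Let $h$ be a rational map of degree $d$, with Julia set $J$ and equilibrium measure $\mu$.

\begin{proposition}\label{prop:system}
For each $x\in J$, let $\Wc_x$ be a set of germs at $x$ of continuous potentials of $\mu$. Assume that these sets are not all empty and that:
\begin{enumerate}
\item[(a)] any two elements of $\Wc_x$ differ by a constant;
\item[(b)] an element of $\Wc_x$ defines an element of $\Wc_y$ for all $y\in J$ near $x$;
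\item[(c)] if $w\in\Wc_{h(x)}$, then $d^{-1}w\circ h\in\Wc_x$;
\item[(d)] if $w\in\Wc_x$, then $(d/e)h_*w\in\Wc_{h(x)}$, where $e$ is the local degree of $h$ at $x$ and $h_*$ denotes the sum over the $e$ local preimages.
\end{enumerate}
Then $h$ has an exceptional point.
\end{proposition}

\begin{proof}
The images of any non-empty open subset of $J$ cover $J$. So no $\Wc_x$ is empty, by (b) and (d). By (a) and (b), the forms $\frac1{i\pi}\partial w$ glue to a $(1,0)$-form $\xi$ on a neighborhood of $J$, with $\dbar\xi=\mu$. By (c), $h^*\xi=d\cdot\xi$ near $J$.

Let $\chi$ be a cut-off function equal to $1$ near $J$ and supported in a small neighborhood of $J$. For $\phi$ holomorphic on the Fatou set, put
$$\ell(\phi):=-\int\phi\,\dbar\chi\wedge\xi .$$
This does not depend on $\chi$, because $\xi$ is holomorphic outside $J$. By Stokes' theorem, $\ell(1)=1$. In particular, the Fatou set is not empty. Using $\chi\circ h$ as the cut-off function, we obtain the first of the identities
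\begin{equation}\label{eq:ell}
\ell(h_*\phi)=d\cdot\ell(\phi),\qquad\ell(\phi\circ h)=\ell(\phi),
\end{equation}
where $h_*$ now denotes the sum over all preimages. The second follows from $h_*(\phi\circ h)=d\cdot\phi$.

For a Fatou component $B$, put $c_B:=\ell(\one_B)$. The set of $B$ with $c_B\ne0$ is finite and non-empty. It is completely invariant, because $\deg(h|_B)\,c_{h(B)}=d\cdot c_B$. After replacing $h$ by an iterate, we thus have a component $B$ with $h^{-1}(B)=B$ and $c_B\ne0$. It is not a rotation domain. Hence $h^n$ converges locally uniformly on $B$ to an attracting or parabolic fixed point $p$.

Choose a coordinate with $\infty\in J\setminus\{p\}$. Let $\phi$ be a rational function with no pole in $B\cup\{p\}$. Then \eqref{eq:ell} gives
$$\ell(\one_B\phi)=\lim_{n\to\infty}\ell(\one_B\,\phi\circ h^n)=c_B\,\phi(p).$$
If $p\in J$, take $\phi(z)=1/(z-x)$ with $x\in J\setminus\{p\}$ tending to $p$. The left side stays bounded and the right side does not. So $p\in B$. Now the first identity in \eqref{eq:ell} gives $\sum_{h(x)=p}\phi(x)=d\cdot\phi(p)$ for every polynomial $\phi$. This means that $h^{-1}(p)=\{p\}$.
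\end{proof}

We give two situations where (a) holds. The first one is a local variant of Lopes' theorem \cite{Lop}.

\begin{lemma}\label{lem:lopes}
Assume that $J=\P^1$, or that $h$ has a repelling cycle whose multiplier $\rho$ has argument outside $\pi\Q$. If, near some point of $J$, the measure $\mu$ has a continuous potential which vanishes on $J$, then $h$ has an exceptional point.
\end{lemma}

\begin{proof}
Let $\Wc_x$ consist of the potentials vanishing on $J$. Properties (b), (c) and (d) are clear. For (a), let $v$ be harmonic on a disc meeting $J$ and zero on $J$. We show that $v=0$. This is obvious if $J=\P^1$.

Otherwise, the disc contains an iterated preimage of the given cycle. In a suitable coordinate $\zeta$ centered there, $J$ is locally invariant under $\zeta\mapsto\rho^{-1/e}\zeta$ for some $e\ge1$. So $v$ vanishes along a sequence $\zeta_n\to0$ whose arguments are equidistributed. This is incompatible with a non-zero leading term ${\rm Re}(c\zeta^j)$.
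\end{proof}

For the second situation, let $(f_t)$ be a non-isotrivial algebraic family over a smooth irreducible curve $H$. A point $(t,z)$ is a \emph{Julia point} if $z$ lies in the Julia set of $f_t$. A function on an open subset of $H\times\P^1$ is \emph{flat} if it is locally constant on each curve $\{f_t^i(z)=f_t^j(z)\}$ with $i\ne j$. Flatness is preserved by $\hat f^*$, and by taking sums over local preimages under $\hat f$.

\begin{lemma}\label{lem:flat}
A flat pluriharmonic function near a Julia point is constant near that point.
\end{lemma}

\begin{proof}
Write the function as ${\rm Re}\,\kappa$ with $\kappa$ holomorphic. Then $\kappa$ is flat. Suppose that it is not constant. Infinitely many graphs of repelling periodic points accumulate at the given point. Since $\kappa$ is constant on them, $\partial_z\kappa\not\equiv0$, and one of these graphs is not contained in $\{\partial_z\kappa=0\}$. So there is a Julia point $(t_0,x)$ where $\partial_z\kappa\ne0$. We can take $t_0$ outside the countable set over which two distinct irreducible periodic curves meet.

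Let $p$ be a repelling periodic point of $f_{t_0}$, of period $N$, which is not in the orbit of a critical point. This excludes only finitely many periodic points. The point $p$ has iterated preimages arbitrarily close to $x$. Transporting $\kappa$ by the corresponding local inverse branch, we get a flat holomorphic function $\kappa_1$ near $(t_0,p)$ such that $(t,\kappa_1)$ are coordinates.

The function $\kappa_1\circ\hat f^N$ is flat. So it is constant on infinitely many level curves of $\kappa_1$, which accumulate at $(t_0,p)$. Hence it is a function of $\kappa_1$ alone. The continuation of $p$ is itself a level curve of $\kappa_1$, and therefore its multiplier is constant. By Theorem \ref{thm:mcmullen}, the $f_t$ are flexible Latt\`es maps.

Locally in $t$, the map $f_t$ is then a quotient of an affine map of $\C/(\Z+\tau(t)\Z)$, where $\tau$ is not constant. The curves $\zeta=x+y\tau(t)$ with $x,y\in\Q$ are preperiodic. By density, the lift of $\kappa$ satisfies
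$$\partial_t\kappa+\frac{{\rm Im}\,\zeta}{{\rm Im}\,\tau}\,\tau'\,\partial_\zeta\kappa=0 .$$
Applying $\partial/\partial\bar\zeta$ gives $\partial_\zeta\kappa=0$, and then $\partial_t\kappa=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:flat}
If $\hat T$ has a flat continuous potential near a Julia point of $H\times\P^1$, then $(f_t)_{t\in H}$ is polynomial.
\end{proposition}

\begin{proof}
The domain of this potential contains Julia points over a non-empty open set of parameters $t$. Fix such a $t$. Let $\Wc_x$ be the set of restrictions to $\{t\}\times\P^1$ of flat continuous potentials of $\hat T$ near $(t,x)$. Lemma \ref{lem:flat} gives (a), and the other properties are clear. By Proposition \ref{prop:system}, $f_t$ has an exceptional point. This is a Zariski closed condition on $t$.
\end{proof}

\section{Extremality of activity currents}

In this section we prove Theorem \ref{thm:extremal} for surfaces. The first step is to turn a decomposition of $T$ into a local potential which is constant on special curves.

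\begin{proposition}\label{prop:potential}
Assume that $T$ is not extremal. Then there are an open set $O$ meeting $\supp T$ and a continuous function $w$ of small growth on $\Lambda$ such that $\ddc w=T$ on $O$, $w$ is pluriharmonic outside $\supp T$, and $w$ is constant on each special curve.
\end{proposition}

\begin{proof}
Let $S$ be closed with $0\le S\le T$, and put $c=\|S\|/\|T\|$. By Proposition \ref{prop:hodge},
$$S=cT+\ddc w_S\quad\text{and}\quad T-S=(1-c)T+\ddc w'$$
with $w_S,w'\in\Pc$. The function $w_S+w'$ is pluriharmonic of small growth, hence constant. So $w_S$ and $-w_S$ both belong to $\Pc$. In particular, $w_S$ is continuous and constant on special curves.

Take $S$ not proportional to $T$. Then $w_S$ is not constant on $\supp T$, by Lemma \ref{lem:energy}(ii) applied to $\pm w_S$. Choose $b$ such that both $O:=\{w_S>b\}$ and $\{w_S<b\}$ meet $\supp T$. The current $S':=\one_OT$ is closed, by Lemma \ref{lem:energy}(i) applied to $\max(w_S,b)$ and $R=T$. Moreover $c':=\|S'\|/\|T\|<1$. The function $w:=w_{S'}/(1-c')$ has the required properties.
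\end{proof}

The second step is to rescale $w$ along a special curve. We use the notation of Lemma \ref{lem:chart} and \eqref{eq:similar}.

\begin{lemma}\label{lem:limit}
Let $v_n$ be continuous functions on $\Delta\times D$ converging locally uniformly to $v$. Assume that $v_n$ is locally constant on the preimage by $L_n$ of each special curve. Then $v\circ\Psi^{-1}$ is flat, for any local inverse of $\Psi$.
\end{lemma}

\begin{proof}
Let $Z=\{f_\lambda^i(z)=f_\lambda^j(z)\}\subset\Lambda\times\P^1$. Near a general point, the curve $\Psi^{-1}(Z)$ is a graph over a disc in the $t$-plane. By Hurwitz's theorem, $\Psi_n^{-1}(Z)$ contains an irreducible branched cover of this disc, and these covers converge to the graph. The map $L_n$ sends such a cover into a special curve, so $v_n$ is constant on it. Hence $v$ is constant on the graph. By continuity, $v$ is locally constant on $\Psi^{-1}(Z)$.
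\end{proof}

We also need some explicit graphs. Take any finite number of repelling periodic points of $f_{\lambda_0}$ which are close to $\varphi_{\lambda_0}(0)$ and different from it. After shrinking $\Delta$, the preimages by $\Psi$ of their continuations contain disjoint graphs $z=\gamma_i(t)$, with $\gamma_i$ nowhere zero. By \eqref{eq:similar}, there are graphs $z=\gamma_{i,n}(t)$, with $\gamma_{i,n}\to\gamma_i$, which $L_n$ maps into special curves. Note that $\Psi$ is locally biholomorphic at $(t,\gamma_0(t))$ and sends this point to a Julia point.

\begin{proof}[Proof of Theorem \ref{thm:extremal} for $m=2$]
Suppose first that $(f,a)$ is fibered. There is a non-constant rational function $\pi$ on $\Lambda$ such that the conjugacy class of $(f_\lambda,a(\lambda))$ is locally constant on general fibers of $\pi$. Then $T$ vanishes on these fibers. So $T\wedge d\pi\wedge d\bar\pi=0$, and $d\pi\wedge T=0$ by the Cauchy--Schwarz inequality. For every smooth $\phi:\P^1\to[0,1]$, the current $\phi(\pi)T$ is therefore closed on a Zariski open set. It is closed on $\Lambda$ by the Skoda--El Mir theorem. As $T$ has no mass on the fibers of $\pi$, it is not extremal. This argument is valid in every dimension.

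\medskip
Suppose now that $(f,a)$ is not fibered and that $T$ is not extremal. Take $O$ and $w$ from Proposition \ref{prop:potential}, and apply Lemma \ref{lem:chart} to $O$. We first show that $f$ is polynomial.

Let $\Gamma$ be a continuous potential of $\hat T$ near $\Psi(0,0)$ in $\Lambda\times\P^1$. By \eqref{eq:similar}, on a small bidisc and for $n$ large,
$$w_n:=d^{k+nN}w\circ L_n=\Gamma\circ\Psi_n+{\rm Re}\,\eta_n$$
with $\eta_n$ holomorphic. Since $w_{n+1}=d^Nw_n\circ L_1$, the function $\eta_{n+1}-d^N\eta_n\circ L_1$ has uniformly bounded real part. After shrinking the bidisc, it is uniformly bounded up to an additive constant.

Choose $q$ with $d^N(\inf|r|)^{-q-1}\le1/2$. Let $Q\eta$ denote the part of the Taylor series of $\eta$ in $z$ formed by the terms of degree larger than $q$. The Schwarz lemma gives $\|Q\eta_{n+1}\|_\infty\le\frac12\|Q\eta_n\|_\infty+C$. So $Q\eta_n$ is bounded. In other words, up to a bounded error, $\eta_n$ is a polynomial of degree at most $q$ in $z$.

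Take graphs $\gamma_0,\dots,\gamma_q$ as above. The function $w_n$ is constant on the graph of $\gamma_{i,n}$. So, on a smaller disc $\Delta$,
$$\eta_n(t,\gamma_{i,n}(t))=C_{i,n}+O(1)$$
for some constants $C_{i,n}$. Subtracting constants from $w_n$ and $\eta_n$, we may assume that $C_{0,n}=0$. Put $M_n:=1+\max_i|C_{i,n}|$. Lagrange interpolation in $z$ shows that $\eta_n/M_n$ is uniformly bounded. After extraction, it converges to a holomorphic function $\eta$.

Suppose that $M_n\to\infty$ along a subsequence. Then $\eta$ vanishes on the graph of $\gamma_0$ and has modulus $1$ on another graph, so it is not constant. Also $w_n/M_n\to{\rm Re}\,\eta$. This contradicts Lemmas \ref{lem:limit} and \ref{lem:flat}. Hence $M_n$ is bounded, and a subsequence of $w_n$ converges to a continuous potential of $\Psi^*\hat T$. By Lemma \ref{lem:limit} and Proposition \ref{prop:flat}, $f|_H$ is polynomial. By the choice of $H$, so is $f$.

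\medskip
We can now write $T=\ddc G$, where $G=\lim d^{-n}\log^+|a_n|$. The function $G$ is continuous, vanishes on special curves and is pluriharmonic on $\{G>0\}$. Near $\lambda_0$, write $w-G-w(\lambda_0)={\rm Re}\,\kappa$, with $\kappa$ holomorphic and zero on $H$. Then $\kappa$ is locally constant on special curves.

We claim that $\kappa=0$. Otherwise $\kappa=c(t)z^j+O(z^{j+1})$ with $j\ge1$ and $c\not\equiv0$. Restrict $t$ to a disc where $c$ does not vanish. For $n$ large, $\kappa\circ L_n$ takes a constant value $\kappa_n\ne0$ on the graph of $\gamma_{0,n}$, and
$$\kappa_n^{-1}\,\kappa\circ L_n\to\big(z/\gamma_0(t)\big)^j .$$
This again contradicts Lemmas \ref{lem:limit} and \ref{lem:flat}, and the claim follows.

As $\lambda_0\in\supp T$, some component $\Omega$ of $\{G>0\}$ meets the neighborhood of $\lambda_0$ where $w-G$ is constant. The function $w-G$ is pluriharmonic on $\Omega$, hence constant on $\Omega$. Thus $\one_\Omega G$ is a psh function of small growth. It vanishes at $\lambda_0$ and is positive on $\Omega$, which is impossible.
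\end{proof}

\section{Equidistribution for irreducible hypersurfaces}\label{sec:equi}

Throughout this section, $(f,a)$ is not fibered and $f$ is not polynomial. Theorem \ref{thm:equi} will follow from a Liouville property for $\Pc$. We begin with the case which extremality does not cover.

We use the following consequence of Ahlfors' theory \cite[Chapter 5]{Hay}. Fix five round discs in $\P^1$ with disjoint closures. Let $\phi$ be a holomorphic map from a closed disc $B$ to $\P^1$, let $A=\int_B\phi^*\FS$, and let $L$ be the length of $\phi|_{\partial B}$. Then at least $A-CL$ subdomains of $B$ are mapped biholomorphically onto one of the five discs. The constant $C$ depends only on these discs.

\begin{proposition}\label{prop:harmonic}
There is no bounded $T$-psh function $v\le0$ which vanishes on $\supp T$ and is such that $T+\ddc v$ has no mass on $\supp T$.
\end{proposition}

\begin{proof}
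Suppose that $v$ exists. Take $H$ and the coordinates $(t,z)$ from Lemma \ref{lem:chart}. For $t_0\in\Delta$, let $\tau$ and $s$ be the slices of $T$ and $T+\ddc v$ on $\{t=t_0\}$. Put $K:=\supp\tau$, $\lambda_*:=(t_0,0)$ and $h:=f_{\lambda_*}$. Then $\lambda_*\in K\subset\supp T$. By Fubini's theorem, $s(K)=0$ for almost every $t_0$.

We can choose $t_0$ so that, in addition, $h$ has no exceptional point and satisfies the first assumption of Lemma \ref{lem:lopes}. This is clear if $f|_H$ is a Latt\`es family. Otherwise, by Theorem \ref{thm:mcmullen}, infinitely many periodic curves have non-constant multiplier. One of them is repelling over an open subset of $\Delta$, and almost every $t_0$ in this subset works.

Fix five small discs with disjoint closures, centered on the Julia set $J$ of $h$. For such a disc $U$, let $U'\Subset U$ be a concentric disc, and let $\Gamma$ be a continuous potential of $\hat T$ near $\{\lambda_*\}\times\overline U$. Put $\Gamma_*:=\Gamma(\lambda_*,\cdot)$. Denote by $B_\epsilon$ the disc of radius $\epsilon$ centered at $\lambda_*$ in $\{t=t_0\}$.

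Fix a small $\epsilon>0$. For radii $\epsilon'\in[\epsilon/2,\epsilon]$, the area $\int_{B_{\epsilon'}}a_n^*\FS$ is comparable to $d^n$, since $\tau(B_{\epsilon/2})>0$. By the Cauchy--Schwarz inequality, $a_n|_{\partial B_{\epsilon'}}$ has length $O(d^{n/2})$ for one of these radii. So, for $n$ large, over one of the five discs $U$ there are at least $c_\epsilon d^n$ inverse branches $\iota:U\to B_\epsilon$ of $a_n$, with disjoint images. At least half of these images have area $O(d^{-n})$. We keep only those. The diameters of the sets $\iota(U')$ then tend to $0$ uniformly as $n\to\infty$.

For each branch, $\Gamma_\iota(z):=\Gamma(\iota(z),z)$ is a potential of $d^n\iota^*\tau$. It is uniformly close to $\Gamma_*$ when $\epsilon$ is small. So it is not harmonic on $U'$, and $\iota(U')$ meets $K$. Thus the disjoint sets $\iota(U')$ lie in smaller and smaller neighborhoods of $K$, and their total $s$-measure tends to $0$. Consequently, there are an integer $n$ and a branch $\iota$ with $d^ns(\iota(U'))\le\epsilon$. For this branch, put
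$$P_\epsilon:=\Gamma_\iota+d^n\,v\circ\iota .$$
This function is subharmonic on $U'$, with Riesz mass at most $\epsilon$. Moreover $P_\epsilon\le\Gamma_\iota$, with equality on $\supp\ddc\Gamma_\iota$.

Let $\epsilon\to0$ along a sequence for which $U$ is fixed. Then $\Gamma_\iota\to\Gamma_*$ uniformly. So every point of $J\cap U'$ is a limit of points where $P_\epsilon=\Gamma_\iota$. In particular, a subsequence of $P_\epsilon$ converges in $L^1_{\rm loc}$ to a harmonic function $P\le\Gamma_*$. Hartogs' lemma gives $P\ge\Gamma_*$ on $J\cap U'$. Hence $\Gamma_*-P$ is a potential of the equilibrium measure of $h$ which vanishes on $J\cap U'$. This contradicts Lemma \ref{lem:lopes}.
\end{proof}

\begin{theorem}\label{thm:liouville}
Every function in $\Pc$ is constant.
\end{theorem}

\begin{proof}
Let $u\in\Pc$. It is enough to treat the functions $\max(u,-k)$, so we assume that $u$ is bounded below. By Lemma \ref{lem:energy}(i), all the currents $\one_{\{u>b\}}T$ are closed. Since $T$ is extremal, $u$ is constant almost everywhere for $T\wedge\omega$. We may assume that this constant is $0$. By Lemma \ref{lem:energy}(ii), $u\le0$ and $u=0$ on $\supp T$.

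Put $S:=T+\ddc u$. By Lemma \ref{lem:energy}(i), $\|S\|=\|T\|$ and $S\wedge T=0$. The same lemma with $R=S$ shows that $\one_{\{u=0\}}S$ is closed. Demailly's inequality for the maximum of two psh functions (see \cite{GZ}) gives
$$T=T+\ddc\max(u,0)\ge\one_{\{u=0\}}S .$$
Hence $\one_{\{u=0\}}S=cT$ with $0\le c\le1$.

If $c<1$, then $v:=u/(1-c)$ satisfies $T+\ddc v=(1-c)^{-1}\one_{\{u<0\}}S$. This contradicts Proposition \ref{prop:harmonic}. So $c=1$, and $S=T$ because the masses agree. Thus $u$ is pluriharmonic and bounded, hence constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi} for $m=2$]
Part (2) follows from Proposition \ref{prop:hodge} and Theorem \ref{thm:liouville}.

For (1), we also write $H_j$ for the closure of $H_j$ in $X_n$. There is an effective exceptional $\R$-divisor $E$ on $X_n$ such that $\{\omega\}-\{E\}$ is a K\"ahler class. Since $H_j\cdot E\ge0$, the currents $[H_j]/\deg H_j$ have bounded mass on each $X_n$. From any subsequence we can thus extract one which converges on every $X_n$, say to $S_n$. The currents $S_n$ are compatible under push-forward.

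Distinct irreducible curves have non-negative intersection, so $\{S_n\}^2\ge0$. By \eqref{eq:mass} and the assumption on $H_j$, we have $0\le\{S_n\}\cdot\{\theta_n\}\le Cd^{-n}$. Proposition \ref{prop:hodge} and Theorem \ref{thm:liouville} show that the limit equals $T/\|T\|$ on $\Lambda$. Its total mass on $X$ is $1$, so it has no mass on $X\setminus\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:extremal} and \ref{thm:equi} for $m\ge3$]
The fibered case has already been treated. Let $Y$ be the section of $X$ by a linear subspace of codimension $m-2$, chosen according to the invariant probability measure on the Grassmannian. The mean of $[Y]$ is $\omega^{m-2}$. A general $Y$ is a smooth irreducible surface. The restricted pair is not fibered, and the restricted family is not polynomial unless $f$ is.

We use the following standard facts about a closed positive $(1,1)$-current $R$ on $X$. For almost every $Y$, the slice $R|_Y$ is defined and has the same mass as $R$. It has no mass on $X\setminus\Lambda$ if $R$ has none. Two currents with the same slices for almost every $Y$ are equal.

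If $S$ is closed and $0\le S\le T$, the surface case gives $S|_Y=cT|_Y$ for almost every $Y$, with $c=\|S\|/\|T\|$. So $S=cT$. This proves Theorem \ref{thm:extremal}.

Let $S$ be as in Theorem \ref{thm:equi}(2). For every $b>0$, by the theorems of Siu and Skoda, $e^{-b\phi}$ is locally integrable outside an algebraic set of codimension at least $2$, where $\phi$ denotes a local potential of $S$. By Fubini's theorem, the same is true on almost every $Y$, for all integers $b$. Hence $S|_Y$ has no mass on curves. Also $S|_Y\wedge T|_Y=0$ for almost every $Y$. We conclude as before.

Finally, let $S$ be a limit of a subsequence of $[H_j]/\deg H_j$ on $X$. After a further extraction, for almost every $Y$ the slices converge to $S|_Y$, and $\int_{H_j\cap Y}T=o(\deg H_j)$. By Bertini's theorem, the curves $H_j\cap Y$ are reduced, irreducible and pairwise distinct for almost every $Y$. The surface case gives $S|_Y=T|_Y/\|T\|$. Hence $S=T/\|T\|$.
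\end{proof}

\begin{remark}
The identity $T\wedge T=0$ is essential to the proofs. We make no claim about the sum of the activity currents of several marked points, about special subvarieties of higher codimension, or about the distribution of special hypersurfaces in polynomial families.
\end{remark}

\end{document}
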